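# The critical window of conic phase transitions for matrices with i.i.d. entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be the number of random linear equations, with i.i.d. centered subexponential coefficients, needed to cut a convex cone in $\mathbb R^n$ down to the origin. We show that $T$ equals the statistical dimension $\delta$ of the cone up to $(1+\sqrt\delta)\,\mathrm{polylog}(n)$. We also prove a quantitative central limit theorem for $T$, in which the skewness and kurtosis of the coefficients give explicit corrections to the mean and variance. This yields a criterion for the whole transition curve to be universal. Consequences include an asymptotic Wendel formula without symmetry and the universality of the success probabilities of $\ell_1$ minimization.

## 1. Introduction

Let $K\subset\mathbb R^n$ be a convex cone (Borel, not necessarily closed). Let $a_1,a_2,\dots$ be independent vectors whose coordinates are independent copies of a variable $\xi$ with mean $0$ and variance $1$. Put
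$$T=T(K)=\min\{m\ge 0:\ K\cap a_1^\perp\cap\dots\cap a_m^\perp=\{0\}\}.$$
Let $A_m$ be the matrix with rows $a_1,\dots,a_m$. If $K=\mathbb R^n_+$, then $T>m$ means that the convex hull of the columns of $A_m$ contains the origin. If $K$ is the descent cone of a convex function $f$ at $x_0$, then $T\le m$ means that $x_0$ is the unique minimizer of $f$ subject to $A_mx=A_mx_0$.

Let $\Pi$ be the projection onto the closure of $K$ and let $g$ be a standard Gaussian vector. Define
$$\delta=\mathbb E|\Pi g|^2,\qquad \tau^2=\operatorname{Var}|\Pi g|^2-2\delta,\qquad \sigma=\mathbb E\,\Pi g\in\mathbb R^n,\qquad \beta=\mathbb E\sum_j(g_j^2-1)(\Pi g)_j .$$
The statistical dimension $\delta$ and the number $\tau^2$ are the mean and variance of the conic intrinsic volumes of $K$.

### Previous results

For Gaussian $\xi$ the problem is well understood. Building on Gordon [Go], Amelunxen, Lotz, McCoy and Tropp [ALMT] showed that $T=\delta+O(\sqrt\delta)$ in probability. Goldstein, Nourdin and Peccati [GNP] proved that $T$ is asymptotically $\mathcal N(\delta,\tau^2)$ when $\tau^2\asymp\delta\to\infty$. Kabluchko [Ka] proved the central limit theorem for intrinsic volumes whenever $\tau\to\infty$. All of this rests on rotation invariance.

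On the basis of large experiments, Donoho and Tanner [DT] hypothesized that the success probabilities of $\ell_1$ minimization are asymptotically the same for many non-Gaussian matrices. Universality of the *location* of this transition was proved by Bayati, Lelarge and Montanari [BLM]. For general cones and independent symmetric entries, Oymak and Tropp [OT] proved $T=\delta+o(n)$; see also [ASH]. These results do not reach the window of width $\sqrt\delta$ in which the transition takes place.

For the orthant, sign symmetry gives more. Wendel [We] showed that the convex hull of $n$ independent symmetric vectors in general position in $\mathbb R^d$ contains $0$ with probability
$$p_{n,d}=1-2^{1-n}\sum_{k<d}\binom{n-1}{k}.$$
Tikhomirov [Ti] extended this, with exponentially small error, to i.i.d. symmetric subgaussian coordinates. He asked whether the formula holds asymptotically for mean-zero coordinates without symmetry.

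### New results

Put $\kappa_3=\mathbb E\xi^3$ and $\kappa_4=\mathbb E\xi^4-3$. For $K\ne\{0\}$ define
$$\mu=\delta-\frac{\kappa_3^2\,\beta}{3\delta^2}\sum_j\sigma_j^3,\qquad\qquad v=\tau^2+\frac{\kappa_4}{\delta}\sum_j\sigma_j^4 .$$
Since $\kappa_4\geq-2$, Lemma 5 below shows that $v\ge0$. Let $\Phi$ be the standard normal distribution function.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $n\ge3$, and suppose that $\mathbb Ee^{|\xi|/B_0}\le2$ with $B_0\ge1$. Put $L=2B_0\log n$. Put $N=1$ if $\kappa_3=0$, and $N=n^{1/3}$ otherwise. Then for every convex cone $K\neq\{0\}$ in $\mathbb R^n$:*

**(a)** $\ \mathbb P\big(|T-\delta|>L^C(1+\sqrt\delta)\big)\le n^{-10}$.

**(b)** *If $v>0$, then*
$$\sup_{x\in\mathbb R}\Big|\mathbb P(T\le x)-\Phi\Big(\frac{x-\mu}{\sqrt v}\Big)\Big|\le L^C\Big(\frac\delta v\Big)^2\frac{N}{\sqrt\delta}.$$

No symmetry or continuity of $\xi$ is assumed. Part (a) is informative as soon as $\delta$ exceeds a power of $L$. So is part (b) when $\kappa_3=0$ and $v\asymp\delta$. In that case its rate is optimal up to the factor $L^C$, because $T$ is an integer.

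Write $T^G$ for $T$ with Gaussian entries. The corollaries keep the moment assumption and the notation of Theorem 1.

**Corollary 2 (criterion for universality).** *Fix $\xi$ and $c>0$. Consider cones in $\mathbb R^n$, $n\to\infty$, with $\min(\tau^2,v)\ge cn$. If $\|\sigma\|_\infty=o(\sqrt n)$, then*
$$\sup_m|\mathbb P(T\le m)-\mathbb P(T^G\le m)|\to0 .$$
*If $\kappa_4\ne0$, the converse also holds.*

**Corollary 3 (Donoho–Tanner universality in the window).** *Let $x_0\in\mathbb R^n$ have $k$ nonzero entries, where $1\le k\le(1-c)n$ and $c>0$. Uniformly in $m$, the probability that $\ell_1$ minimization recovers $x_0$ from $A_mx_0$ differs from its Gaussian value by at most $C_c\,L^CN/\sqrt k$. The same holds for $x_0\ge0$ with the added constraint $x\ge0$.*

**Corollary 4 (Wendel's formula without symmetry).** *Let $n>d$, and let $X_1,\dots,X_n\in\mathbb R^d$ be independent with i.i.d. coordinates distributed as $\xi$. Then*
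$$\big|\mathbb P(0\in\operatorname{conv}\{X_1,\dots,X_n\})-p_{n,d}\big|\le L^Cn^{-1/6}.$$
*The difference still tends to $0$ if $\xi$ is fixed and only $\mathbb E|\xi|^{p}<\infty$, for a sufficiently large absolute constant $p$.*

Both corrections in Theorem 1 can matter. For the Lorentz cone $\{(x_1,x'):x_1\ge|x'|\}$, one has $\Pi g=\frac12(g_1+|g'|)(1,g'/|g'|)$ outside an event of exponentially small probability. Thus $\delta=n/2$, $\tau^2\sim n/2$ and $\sigma\sim\frac12\sqrt n\,e_1$. The limiting normal law has variance $n/2$ for Gaussian entries and $n/4$ for $\pm1$ entries. If the constraint $x'\ge0$ is added, the same formula holds with $g'_+$ in place of $g'$, and $\delta-\mu$ has order $\kappa_3^2\sqrt n$.

We do not claim that the logarithmic factors or the factor $n^{1/3}$ are sharp. We use more moments than [OT], and we do not recover the exponentially small error of [Ti] for the symmetric orthant problem.

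### Method

We cut the cone by one hyperplane at a time. In the Gaussian case, the Crofton formula says that each cut lowers $\delta$ by essentially $1$ on average. There are about $\delta$ cuts, so we need a substitute for this formula with error $o(\delta^{-1/2})$.

The effect of cutting by $a^\perp$ is an exact integral along the line $g+ta$. Conditionally on the point $g+ta$, the projection and its derivative there are fixed, while the coordinates of $a$ remain independent. Only linear and quadratic forms in independent variables are then left to estimate. A martingale argument in the manner of Bolthausen [Bo] finishes the proof.

## 2. Preliminaries

The letters $C,c$ denote positive absolute constants that may change from line to line.

### Reductions

*We may assume that $K$ is polyhedral.* Let $K_i^-$ be generated by the first $i$ points of a countable dense subset of $K$. Let $K_i^+$ be the polar of the analogous approximation to the polar cone $K^\circ$. The projections onto $K_i^\pm$ converge pointwise to $\Pi$, so $\delta,\tau,\sigma,\beta$ converge. Also $T(K_i^-)\le T(K)\le T(K_i^+)$.

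*We may assume that $n$ exceeds $B_0$ and any given absolute constant.* To arrange this, add zero coordinates. This changes $L$ and $N$ by factors of at most $L^C$.

*We may assume that $|\xi|\le B:=B_0\log^2n$.* Let $E$ be the union of $\{|\xi|>B\}$ and an independent event of probability $e^{-(\log^2n)/2}$. Then $\mathbb E[\xi^2\mid E]\le2$. On $E$, replace $\xi$ by its conditional mean plus an independent random sign times its conditional standard deviation. The new variable has mean $0$ and variance $1$ and is bounded by $B$. Its third and fourth moments differ from the old ones by $O(e^{-c\log^2n})$. With probability $1-O(e^{-c\log^2n})$, the first $n^C$ rows are unchanged. Since (b) is trivial unless $v\ge\delta^{3/4}\ge1$, it suffices to prove the theorem for the new variable.

From now on $L=B\log n$, which is at most a power of the original $L$. There are two cases.

- In the *balanced case*, $|\kappa_3|\le1/n$, $N=1$, and we set $\chi=0$.
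- In the *skewed case*, $N=n^{1/3}$, and we set $\chi=\kappa_3^2\beta\sum_j\sigma_j^3/(3\delta^2)$.

In both cases $\mu=\delta-\chi$.

### Conventions

A quantity is *negligible* if it is $O(e^{-c\log^2n})$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le L^CY$ w.o.p. For deterministic quantities this just means $|X|\le L^CY$.

Every variable to which we apply this notation has second moment at most $n^C$. Exceptional events therefore contribute negligibly to expectations. By Fubini's theorem and Markov's inequality, bounds with $Y\ge n^{-C}$ can be integrated over a parameter and passed through conditional expectations. We do this without further comment.

We use standard inequalities: Hoeffding, Azuma, Hanson–Wright, Berry–Esseen, Pinsker, Gaussian concentration and Gaussian Poincaré. For locally Lipschitz $F$ and $U$ with polynomially bounded derivatives, Gaussian integration by parts gives
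$$\mathbb E\big[F\,(\langle g,U\rangle-\operatorname{div}U)\big]=\mathbb E\langle\nabla F,U\rangle,\qquad \mathbb E(\langle g,U\rangle-\operatorname{div}U)^2\le\mathbb E|U|^2+\mathbb E\|\nabla U\|_{\rm HS}^2. \tag{1}$$

### Three lemmas

For polyhedral $K$, the map $\Pi$ is piecewise linear. Its derivative $H(y)$ exists almost everywhere and is the orthogonal projection onto the span of a face. We have
$$H(y)y=H(y)\Pi y=\Pi y,\qquad \nabla\tfrac12|\Pi y|^2=\Pi y,\qquad |\Pi y|=\operatorname{dist}(y,K^\circ)=\sup_{x\in K,\,|x|\le1}\langle x,y\rangle .$$
Put $Q=|\Pi g|^2$ and $V=\operatorname{tr}H(g)$. Given $V$, the variable $Q$ is chi-squared with $V$ degrees of freedom [MT]. Hence $\mathbb EV=\delta$ and $\operatorname{Var}V=\tau^2$.

The first lemma is purely Gaussian; see [GNP, Ka] for related results.

**Lemma 5.** *We have $\max(|\sigma|^2,\,2|\sigma|^4/\delta)\le\tau^2\le2\delta$. Moreover, $\beta=\mathbb E\sum_jg_jH_{jj}(g)$ and $|\beta|\le\min\big(\sqrt{2n\delta},\,C(\delta+1)\sqrt{\log n}\big)$.*

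*Proof.* Poincaré's inequality gives $\operatorname{Var}Q\le4\delta$, so $\tau^2\le2\delta$. Integration by parts gives $\mathbb E[gQ]=2\sigma$ and $\mathbb E[g(Q-V)]=\sigma$. Thus $\mathbb E[gV]=\sigma$.

The variables $V-\delta$ and $Q-V$ are orthogonal, with variances $\tau^2$ and $2\delta$. Apply $|\mathbb E[gY]|^2\le\mathbb EY^2$ to $Y=2\delta(V-\delta)+\tau^2(Q-V)$. This gives
$$|\sigma|^2\le\frac{2\delta\tau^2}{2\delta+\tau^2}\le\min\big(\tau^2,\sqrt{\delta\tau^2/2}\big).$$
The formula for $\beta$ is another integration by parts, and it gives $|\beta|\le\mathbb E[\|g\|_\infty V]$. Cauchy–Schwarz, applied to this bound and to the definition of $\beta$, finishes the proof. ∎

Write $\|z\|_K=\sup\{|\langle z,x\rangle|:x\in K,\ |x|\le1\}$.

**Lemma 6.** *Let $\delta\ge1$ and $q=\log^2n$. If $\zeta$ has independent centered coordinates with $\|\zeta_j\|_{L^q}\le L^C\alpha$, then $\|\zeta\|_K\prec\alpha\sqrt\delta$.*

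*Proof.* Use symmetrization, the contraction principle, and comparison of random signs with Gaussians. The $L^q$ norm of $\|\zeta\|_K$ is then at most
$$C\,\big\|\|\zeta\|_\infty\big\|_{L^q}\,\big\|\|g\|_K\big\|_{L^q}\le Cn^{1/q}L^C\alpha\,(\sqrt\delta+\sqrt q).$$
Apply Markov's inequality. ∎

The next lemma allows discrete laws and arbitrary coefficient vectors $p$.

**Lemma 7.** *Let $b$ have independent centered coordinates with $|b_j|\le2B$, second moments $m_{2,j}\in[\frac12,2]$ and third moments $m_{3,j}$. Let $H$ be an orthogonal projection, let $p\in\mathbb R^n$ and $z\in\mathbb R$, and put $Z=z+\langle b,p\rangle$. Let $h(x)=x_+$ or $h(x)=(-x)_+$, with $h'(0)=0$. Then*
$$\mathbb E\Big[\Big(|Hb|^2-\sum_jm_{2,j}H_{jj}\Big)h(Z)\Big]=\Big(\sum_jm_{3,j}H_{jj}p_j\Big)\mathbb Eh'(Z)+O(L^C|p|).$$

*Proof.* Put $\ell_j=\sum_{i\ne j}H_{ji}b_i$ and $Y_j=b_j\ell_j+H_{jj}(b_j^2-m_{2,j})$. The left side is $\sum_j\mathbb E[Y_jh(Z)]$.

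Put $Z_j=Z-p_jb_j$ and $E_j=\{|Z|\le2B|p_j|\}$. Off $E_j$, the numbers $Z$ and $Z_j$ have the same sign. Therefore
$$h(Z)=h(Z_j)+p_jb_jh'(Z_j)+O(B|p_j|1_{E_j}),\qquad h'(Z_j)=h'(Z)+O(1_{E_j}).$$
Since $b_j$ is independent of $(\ell_j,Z_j)$,
$$\mathbb E[Y_jh(Z)]=p_j\,\mathbb E\big[(m_{2,j}\ell_j+m_{3,j}H_{jj})h'(Z)\big]+O\big(B^3|p_j|\,\mathbb E[(1+|\ell_j|)1_{E_j}]\big).$$
The off-diagonal part of $H$ has operator norm at most $1$. Hence $\sum_jp_jm_{2,j}\ell_j$ has $L^2$ norm $O(|p|)$. Hoeffding's inequality gives $\mathbb E[(1+|\ell_j|)1_{E_j}]\le CL\,\mathbb P(E_j)+1/n$.

It remains to bound $\sum_j|p_j|\mathbb P(E_j)$. Discard the zero coordinates of $p$, order the others so that $|p_1|\le|p_2|\le\cdots$, and put $R_j=\sum_{i\le j}p_i^2$. Condition on $(b_i)_{i>j}$ and apply Berry–Esseen to $\sum_{i\le j}p_ib_i$. This gives $\mathbb P(E_j)\le CB|p_j|/\sqrt{R_j}$. Finally, $\sum_jp_j^2/\sqrt{R_j}\le2|p|$. ∎

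## 3. An approximate Crofton formula

In Sections 3 and 4 we assume $\delta\ge d_0:=L^{C_0}$, where $C_0$ is a large absolute constant. The exponents implicit in $\prec$ do not depend on $C_0$.

Let $a=a_1$ be independent of $g$, and let $\Pi'$ be the projection onto $K'=K\cap a^\perp$. Put
$$D=\tfrac12|\Pi g|^2-\tfrac12|\Pi'g|^2,\qquad X=\langle a,\Pi g\rangle .$$
Call $w(y)$ a *weight* if it is one of
$$1,\qquad\langle e,y\rangle\ \ (|e|=1),\qquad\frac{|\Pi y|^2-\delta}{\sqrt\delta},\qquad\frac1{\sqrt n}\sum_j(y_j^3-3y_j).$$
The last weight is allowed only in the skewed case. Put $\varepsilon=\delta^{-1/2}$ in the balanced case and $\varepsilon=\delta^{-1/4}$ in the skewed case.

**Proposition 8.** *We have*
$$D=\frac{X^2}{2\delta}+O_\prec(\delta^{-1/2}),\qquad D\prec1. \tag{2}$$
*If also $\delta\ge N^2$, then uniformly over weights $w$,*
$$2\,\mathbb E[w(g)D]=\Big(1+\frac\chi\delta\Big)\mathbb Ew(g)+\frac1\delta\,\mathbb E\langle\nabla w(g),\Pi g\rangle+O_\prec\Big(\frac{\varepsilon}{\sqrt\delta}\Big). \tag{3}$$

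*Proof.* Put $s=4L/\sqrt\delta$ and $I=[-s,s]$, and define
$$y_t=g+ta,\qquad p_t=\Pi y_t,\qquad H_t=H(y_t),\qquad\varphi(t)=\tfrac12|p_t|^2 .$$
The function $\varphi$ is convex. Its derivative $\varphi'(t)=\langle a,p_t\rangle$ is Lipschitz, $\varphi'(0)=X$, and $\varphi''(t)=|H_ta|^2$ almost everywhere. Since $(K')^\circ=K^\circ+\mathbb Ra$, we have $D=\varphi(0)-\inf\varphi$. Below, $t\in I$.

**Step 1: the law of $a$ given $y_t$.** Given $y_t$, the coordinates of $a$ are independent. If $y_{t,j}=z$, the law of the $j$th coordinate is proportional to $e^{txz-t^2x^2/2}\,\mathbb P(\xi\in dx)$. Write its mean as $tz+\rho(t,z)$, and its second and third central moments as $m_2(t,z)$ and $m_3(t,z)$.

For $|t|\le1$, the first three $t$-derivatives of these functions are $O(P)$, where $P=(B(1+|z|))^C$. Taylor expansion at $t=0$ gives
$$\begin{gathered}\rho=\tfrac12\kappa_3t^2(z^2-1)+O(|t|^3P),\qquad\partial_t\rho=\kappa_3t(z^2-1)+O(t^2P),\\ m_2=1+\kappa_3tz+O(t^2P),\qquad m_3=\kappa_3+O(|t|P).\end{gathered} \tag{4}$$
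Also $\partial_z\rho=t(m_2-1)$. Let $\rho_t=(\rho(t,y_{t,j}))_j$ and write
$$a=ty_t+\rho_t+b_t .$$
Given $y_t$, the coordinates of $b_t$ are independent and centered, and each lies in an interval of length $2B$.

We have $\mathbb E\rho_t=0$ for every $t$. So both $\rho_t$ and its total derivative $\dot\rho_t=\frac{d}{dt}\rho_t$ have independent centered coordinates. Put $\theta=|\kappa_3|+\delta^{-1/2}$. By (4) and Lemma 6,
$$\|a\|_K\prec\sqrt\delta,\qquad\|\rho_t\|_K\prec\theta/\sqrt\delta,\qquad\|\dot\rho_t\|_K\prec\theta,\qquad|\rho_t|^2\prec n/\delta^2. \tag{5}$$

**Step 2: the first derivative.** Gaussian concentration gives $|p_0|=\sqrt\delta+O_\prec(1)$ and $\|p_0-\sigma\|_\infty\prec1$. Since $\big||p_t|-|p_0|\big|\le s\|a\|_K$, we also have $|p_t|=\sqrt\delta+O_\prec(1)$. Now
$$\varphi'(t)=t|p_t|^2+\langle\rho_t,p_t\rangle+\langle b_t,p_t\rangle .$$
The middle term is $\prec\theta$ by (5). The last is at most $L|p_t|$ in absolute value w.o.p., by Hoeffding's inequality given $y_t$. Thus $\varphi'(-s)<0<\varphi'(s)$ w.o.p., and by monotonicity $\sup_I|\varphi'|\prec\sqrt\delta$.

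Projections satisfy $|p_t-p_0|^2\le\langle p_t-p_0,ta\rangle$, and $\langle g,p_t\rangle=|p_t|^2-t\varphi'(t)$. Consequently,
$$|p_t|^2-Q\prec1,\qquad|p_t-p_0|\prec1,\qquad\langle g,p_t\rangle-Q\prec1. \tag{6}$$

Let $h_t(x)=(-\operatorname{sgn}(t)x)_+$ and $\psi_t=h_t(\varphi'(t))$, so that $\sup_I\psi_t\prec\sqrt\delta$. Integrating between $0$ and a zero of $\varphi'$ gives, w.o.p., the exact identities
$$D=\int_I\psi_t\,dt,\qquad\frac{X^2}2=\int_I\varphi''(t)\,\psi_t\,dt. \tag{7}$$

**Step 3: the second derivative.** Fix $a$ and $t$. For $|\lambda|\le\frac12$, the map $g\mapsto g+\lambda\Pi(g+ta)$ is a bi-Lipschitz bijection with Jacobian $(1+\lambda)^{\operatorname{tr}H_t}$. A change of variables gives
$$\mathbb E\Big[(1+\lambda)^{\operatorname{tr}H_t}\exp\big(-\lambda\langle g,p_t\rangle-\tfrac12\lambda^2|p_t|^2\big)\Big]=1 .$$
Take $\lambda=\pm\delta^{-1/2}$, and use Markov's inequality and (6). This proves the first estimate below. The second follows from it, (4), and Hanson–Wright given $y_t$:
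$$\operatorname{tr}H_t=\delta+O_\prec(\sqrt\delta),\qquad|H_tb_t|^2=\delta+O_\prec(\sqrt\delta). \tag{8}$$

Put $\Lambda_t=|H_t\rho_t|^2$. We have $H_ta=H_tb_t+tp_t+H_t\rho_t$, and the last two terms are determined by $y_t$. Hoeffding's inequality given $y_t$ therefore yields
$$\varphi''(t)=|H_tb_t|^2+O_\prec(1+\Lambda_t). \tag{9}$$
To bound $\Lambda_t$ on average, differentiate:
$$\frac d{dt}\langle\rho_t,p_t\rangle=\langle\dot\rho_t,p_t\rangle+\langle H_t\rho_t,b_t\rangle+t\langle\rho_t,p_t\rangle+\Lambda_t .$$
The second term on the right is at most $L\sqrt{\Lambda_t}\le\frac12\Lambda_t+L^2$ in absolute value w.o.p. By (5), and since $\theta\sqrt\delta\ge1$, it follows that w.o.p.
$$\Lambda_t\le2\frac d{dt}\langle\rho_t,p_t\rangle+L^C\theta\sqrt\delta .$$
Integrate over $I$ and use (5) at the endpoints. Together with $\Lambda_t\le|\rho_t|^2$, this gives
$$\int_I\Lambda_t\,dt\prec\min(\theta,\ n\delta^{-5/2}). \tag{10}$$

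By (8)–(10), $\int_I|\varphi''-\delta|\prec1$. Hence
$$\sup_{t\in I}|\varphi'(t)-X-t\delta|\prec1, \tag{11}$$
and (7) gives $X^2/2-\delta D\prec\sqrt\delta$. This proves (2).

From now on assume $\delta\ge N^2$. Then (10) gives $\int_I\Lambda_t\,dt\prec\delta^{-1/2}$ in both cases. Every weight satisfies
$$w(g)\prec1,\qquad|\nabla w(g)|\prec1,\qquad w(y_t)-w(g)\prec\delta^{-1/2}. \tag{12}$$
For the third weight this follows from (6). For the fourth, expanding the cube gives $w(y_t)-w(g)\prec s+\sqrt n\,s^3$, and $\sqrt n\le\delta$. When no argument is shown, $w$ and $\nabla w$ are evaluated at $g$.

We now split $\varphi''$ in (7) as $\operatorname{tr}H_t+(\varphi''-\operatorname{tr}H_t)$.

**Step 4: the trace term.** For fixed $a$ and $t$, we have $\operatorname{div}_gp_t=\operatorname{tr}H_t$. Since $H_tp_t=p_t$,
$$\langle\nabla_g\psi_t,p_t\rangle=h_t'(\varphi'(t))\,\langle H_ta,p_t\rangle=h_t'(\varphi'(t))\,\varphi'(t)=\psi_t$$
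almost everywhere. So (1) gives
$$\mathbb E[w\,\psi_t\operatorname{tr}H_t]=\mathbb E\big[\big(w\langle g,p_t\rangle-w-\langle\nabla w,p_t\rangle\big)\psi_t\big].$$
Put $Y=w(Q-\delta)-\langle\nabla w,p_0\rangle$. This is a function of $g$, and $Y\prec\sqrt\delta$. By (6) and (7), the integral over $I$ of the last display equals $\delta\,\mathbb E[wD]+\mathbb E[YD]+O_\prec(1)$. By (2), $\mathbb E[D\mid g]=\frac12+O_\prec(\delta^{-1/2})$. Therefore
$$\int_I\mathbb E[w\,\psi_t\operatorname{tr}H_t]\,dt=\delta\,\mathbb E[wD]+\tfrac12\mathbb EY+O_\prec(1). \tag{13}$$

**Step 5: the remaining term.** We claim that
$$\mathcal R:=\int_I\mathbb E\big[w\,(\varphi''(t)-\operatorname{tr}H_t)\,\psi_t\big]dt=-\tfrac12\chi\,\mathbb Ew+O_\prec(\varepsilon\sqrt\delta). \tag{14}$$
By (9) and (10), replacing $\varphi''(t)$ by $|H_tb_t|^2$ changes $\mathcal R$ by $O_\prec(1)$. By (8) and (12), so does the subsequent replacement of $w(g)$ by $w(y_t)$.

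Now condition on $y_t$, and apply Lemma 7 and (4). The errors from (4) are $\prec t^2\sqrt\delta\operatorname{tr}H_t$ and $\prec|t|\,|p_t|\sqrt{\operatorname{tr}H_t}$. Both are $\prec\sqrt\delta$, as is the error in Lemma 7. Define
$$S_1(y)=\sum_jy_jH_{jj}(y),\qquad S_2(y)=\sum_j(\Pi y)_jH_{jj}(y).$$
We obtain
$$\mathcal R=\kappa_3\int_I\mathbb E\Big[w(y_t)\Big(S_1(y_t)\,t\psi_t+S_2(y_t)\,h_t'(\varphi'(t))\Big)\Big]dt+O_\prec(1). \tag{15}$$
Since $S_1(y_t)\prec\delta$ and $S_2(y_t)\prec\delta$, this proves (14) in the balanced case.

**Step 6: the skewed case.** Here $\sqrt n\le\delta^{3/4}$. We first show that
$$\mathbb E\,|S_i(y_t)-\mathbb ES_i(g)|\prec\delta^{3/4},\qquad i=1,2. \tag{16}$$

Start with $t=0$, and write $p=p_0$. Apply the second part of (1) with $U_j=g_jp_j$. It shows that $S_1(g)$ is within $L^C\sqrt\delta$ of $\sum_j(g_j^2-1)p_j$ in $L^2$. The gradient of this sum has norm $\prec\sqrt n$, so Poincaré's inequality gives (16) for $S_1$.

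For $S_2$, let $J=\{j:|\sigma_j|>\delta^{1/4}\}$. Then $|J|\le\sqrt\delta$, so the indices in $J$ contribute at most $\sqrt{|J|}\,|p|\prec\delta^{3/4}$. The other indices contribute $\operatorname{div}U$, where $U_j=\frac12p_j^21_{j\notin J}$. Off $J$ we have $p_j\prec\delta^{1/4}$. Hence $|U|$, $\|\nabla U\|_{\rm HS}$, and the norm of
$$\nabla\langle g,U\rangle=U+H_0\,(g_jp_j1_{j\notin J})_j$$
are all $\prec\delta^{3/4}$. Now (1) and Poincaré's inequality give (16) for $S_2$.

For general $t$, let $\xi'$ be an independent copy of $\xi$. The chi-squared divergence of the law of $y_{t,j}$ from that of $g_j$ is $\mathbb Ee^{t^2\xi\xi'}-1\le t^4$. By additivity of relative entropy and Pinsker's inequality, the total variation distance between $y_t$ and $g$ is at most $\sqrt n\,t^2\prec\delta^{-1/4}$. Since $S_i\prec\delta$ under both laws, (16) follows.

In (15) we may therefore replace $w(y_t)$ by $w(g)$, and $S_i(y_t)$ by the constant $\mathbb ES_i(g)$, at a cost $O_\prec(\delta^{1/4})$. By Lemma 5, $\mathbb ES_1(g)=\beta$. By (11),
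$$\int_It\psi_t\,dt=-\frac{X^3}{6\delta^2}+O_\prec(\delta^{-1}),\qquad\int_Ih_t'(\varphi'(t))\,dt=\frac X\delta+O_\prec(\delta^{-1}).$$
Finally, $\mathbb E[X\mid g]=0$ and
$$\mathbb E[X^3\mid g]=\kappa_3\sum_j(\Pi g)_j^3=\kappa_3\sum_j\sigma_j^3+O_\prec(\delta).$$
Substituting these into (15) proves (14).

**Step 7: conclusion.** By (7), the left sides of (13) and (14) add up to $\frac12\mathbb E[wX^2]=\frac12\mathbb E[wQ]$, up to a negligible error. Solving for $\mathbb E[wD]$ gives (3). ∎

## 4. The effect of one cut on the parameters

For a parameter $f$ of the cone, write $\Delta f=f(K')-f(K)$. Put $u=\sigma/\sqrt\delta$. All parameters, including $u$ and $v/\delta$, are set to zero for the zero cone. By Lemma 5 they are all bounded by $n^C$, and $|u|\le1$.

**Proposition 9.** *If $\delta\ge d_0$, then*
$$\Delta\delta\prec1,\qquad\mathbb E[\Delta\delta+1]\prec\delta^{-1/2}. \tag{17}$$
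*If also $\delta\ge N^2$, then*
$$\Delta\mu\prec1,\qquad\mathbb E[\Delta\mu+1]\prec N/\delta, \tag{18}$$
$$\Delta v\prec1,\qquad\mathbb E\big[\Delta v+(\Delta\mu+1)^2\big]\prec N/\sqrt\delta, \tag{19}$$
$$\Delta(v/\delta)\prec1/\delta,\qquad\mathbb E\,\Delta(v/\delta)\ge-L^CN\delta^{-3/2}. \tag{20}$$

*Proof.* Write $\mathbb E_g$ for expectation over $g$ alone.

**The parameter $\delta$.** We have $\Delta\delta=-2\mathbb E_gD$. Let $\Sigma$ be the covariance matrix of $\Pi g$, so that $\mathbb E_gX^2=\langle a,\sigma\rangle^2+\langle a,\Sigma a\rangle$. Poincaré's inequality gives $\|\Sigma\|_{\rm op}\le1$, and $\operatorname{tr}\Sigma=\delta-|\sigma|^2$. By Hanson–Wright and (2),
$$\Delta\delta+1=|u|^2-\langle a,u\rangle^2+O_\prec(\delta^{-1/2}).$$
This proves (17). With $P_i=\sum_ju_j^i$, it also gives
$$\mathbb E(\Delta\delta+1)^2=2|u|^4+\kappa_4P_4+O_\prec(\delta^{-1/2}). \tag{21}$$

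Assume now that $\delta\ge N^2$, and note that $\varepsilon\le N/\sqrt\delta$. Taking $w=1$ in (3) gives
$$\mathbb E\Delta\delta=-1-\chi/\delta+O_\prec(N/\delta). \tag{22}$$

**Centered weights.** Each nonconstant weight has mean zero and bounded variance. For such a weight we claim that
$$\mathbb E_g[wD]\prec\delta^{-1/2}. \tag{23}$$
Let $W=\mathbb E[w\,(\Pi g)(\Pi g)^{\mathsf T}]$. For every symmetric matrix $S$, Poincaré's inequality gives
$$\operatorname{tr}(WS)=\operatorname{Cov}\big(w,\langle\Pi g,S\,\Pi g\rangle\big)\le C\|S\|_{\rm op}\sqrt\delta .$$
So $W$ has nuclear norm at most $C\sqrt\delta$. Diagonalizing $W$ and using Hoeffding's inequality gives $\mathbb E_g[wX^2]=\langle a,Wa\rangle\prec\sqrt\delta$. Now (2) implies (23).

**The vector $u$.** Since $\sigma=\frac12\mathbb E[gQ]$, we have $\Delta\sigma=-\mathbb E_g[gD]$. Bessel's inequality, (23), and (3) with linear weights give, respectively,
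$$|\Delta\sigma|\prec1,\qquad\|\Delta\sigma\|_\infty\prec\delta^{-1/2},\qquad\Big|\mathbb E\Delta\sigma+\frac\sigma{2\delta}\Big|\prec\frac\varepsilon{\sqrt\delta}.$$
Up to an error of Euclidean norm $\prec\delta^{-3/2}$, we have $\Delta u=\Delta\sigma/\sqrt\delta-u\,\Delta\delta/(2\delta)$. The leading drifts cancel, and
$$|\Delta u|\prec\delta^{-1/2},\qquad\|\Delta u\|_\infty\prec\delta^{-1},\qquad|\mathbb E\Delta u|\prec\varepsilon/\delta .$$
For $i=3,4$, Taylor's formula gives $\Delta P_i=i\sum_ju_j^{i-1}\Delta u_j$ up to an error of at most $C\sum_j(|u_j|+|\Delta u_j|)(\Delta u_j)^2\prec\delta^{-3/2}$. Hence
$$\Delta P_i\prec1/\delta,\qquad\mathbb E\Delta P_i\prec\varepsilon/\delta\qquad(i=3,4). \tag{24}$$

**The variance.** Expand $\mathbb E_g(Q-2D-\delta)^2$, and use $\operatorname{Var}Q=\tau^2+2\delta$ for both cones. This gives the identity
$$\Delta(\tau^2)+(\Delta\delta+1)^2=1-4\,\mathbb E_g[(Q-\delta)D]+4\,\mathbb E_gD^2 .$$
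By (2) and (23), $\Delta(\tau^2)\prec1$. The third weight in (3) gives $\mathbb E[(Q-\delta)D]=1+O_\prec(\varepsilon)$. By (2) and $\|\Pi g-\sigma\|_\infty\prec1$,
$$4\,\mathbb ED^2=\delta^{-2}\,\mathbb E\big[3Q^2+\kappa_4\|\Pi g\|_4^4\big]+O_\prec(\delta^{-1/2})=3+\kappa_4P_4+O_\prec(\delta^{-1/2}).$$
Thus $\mathbb E[\Delta(\tau^2)+(\Delta\delta+1)^2]=\kappa_4P_4+O_\prec(\varepsilon)$. Since $v=\tau^2+\kappa_4\delta P_4$, the estimates (17) and (24) now yield
$$\Delta v\prec1,\qquad\mathbb E\big[\Delta v+(\Delta\delta+1)^2\big]\prec\varepsilon. \tag{25}$$

Next, $\Delta(v/\delta)=\Delta v/\delta-v\,\Delta\delta/\delta^2+O_\prec(\delta^{-2})$, which is $\prec1/\delta$. By (17), (21) and (25),
$$\delta\,\mathbb E\,\Delta(v/\delta)=\tau^2/\delta-2|u|^4+O_\prec(\varepsilon).$$
The main term is nonnegative by Lemma 5. This proves (20).

**The mean.** In the balanced case $\mu=\delta$, so (18) and (19) are already proved. In the skewed case, integration by parts gives $\beta=\frac12\sqrt n\,\mathbb E[wQ]$ for the fourth weight $w$. So $\Delta\beta=-\sqrt n\,\mathbb E_g[wD]$. By (23) and (3),
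$$\Delta\beta\prec\sqrt{n/\delta},\qquad\mathbb E\Delta\beta=-\frac{3\beta}{2\delta}+O_\prec(\sqrt n\,\delta^{-3/4}).$$
Since $\beta\prec\delta$, it follows from (17) that
$$\Delta(\beta\delta^{-1/2})\prec\sqrt n/\delta,\qquad\mathbb E\Delta(\beta\delta^{-1/2})=-\beta\delta^{-3/2}+O_\prec(\sqrt n\,\delta^{-5/4}).$$
Now $\chi=\frac13\kappa_3^2\,\beta\delta^{-1/2}P_3$. By (24) and $n^{2/3}\le\delta\le n$,
$$\Delta\chi\prec\sqrt n/\delta\le N/\sqrt\delta\le1,\qquad\mathbb E\Delta\chi=-\chi/\delta+O_\prec(N/\delta).$$
Together with (22) and (25), this proves (18) and (19). ∎

## 5. Proof of Theorem 1

Let $K_k=K\cap a_1^\perp\cap\dots\cap a_k^\perp$. Give its parameters the subscript $k$, and let $\mathcal F_k$ be generated by $a_1,\dots,a_k$. Each $K_k$ is polyhedral, so Proposition 9 applies to it conditionally on $\mathcal F_k$, as long as $\delta_k$ is large enough.

The sequence $\delta_k$ is nonincreasing. For $d\in\{d_0,2d_0,4d_0,\dots\}$ with $d<\delta$, define the block
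$$J_d=\{k:d<\delta_k\le2d\}.$$
There are $O(\log n)$ blocks. Each is an interval that begins at a stopping time.

We use Azuma's inequality in the following form. Let $Y_k$ be one of our parameters. Suppose that $\Delta Y_k=Y_{k+1}-Y_k\prec\alpha$, conditionally on $\mathcal F_k$, whenever $k\in J_d$. Then, simultaneously for all initial segments of $J_d$ of length at most $4d$,
$$\sum_k\big(\Delta Y_k-\mathbb E[\Delta Y_k\mid\mathcal F_k]\big)\prec\alpha\sqrt d. \tag{26}$$
To see this, truncate the increments at $L^C\alpha$. This changes their conditional means negligibly.

By (17), the conditional drift of $\delta_k$ in a block is at most $-\frac12$. By (26), $\lceil3d\rceil$ steps inside $J_d$ would w.o.p. lower $\delta_k$ by at least $\frac32d-L^C\sqrt d>d$. Hence w.o.p. $|J_d|\le4d$ for all $d$, and all blocks end by time $8n$.

### Part (a)

Let $\nu_0$ be the first $k$ with $\delta_k\le d_0$. Summing (17) and (26) over the blocks gives
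$$\delta_{\nu_0}+\nu_0-\delta\prec\sqrt\delta .$$
Clearly $T\ge\nu_0$.

For the remaining cuts we use the subgaussian escape theorem [Ve, Theorem 9.4.7]. It states that the kernel of $m$ independent isotropic rows, of subgaussian norm at most $CB$, misses a given subset of the sphere of Gaussian width $\omega$ with probability at least $1-2e^{-cm/B^4}$, provided $m\ge CB^4\omega^2$.

The unit vectors of $K_{\nu_0}$ form a set of Gaussian width at most $\sqrt{d_0}$. Hence $T-\nu_0\le CB^4(d_0+\log^2n)$ w.o.p. With $C_0$ now fixed, we conclude that $T-\delta\prec1+\sqrt\delta$. This proves (a).

### Part (b)

Put $r=\min(1,v/\delta)$ and $d_*=L^{2A}r^{-3}N^2$, where $A$ is a large absolute constant. Until the last display, the exponents $C$ do not depend on $A$. If $\delta\le d_*$, the claimed bound is trivial, so assume $\delta>d_*$.

Let $\nu$ be the first $k$ with $\delta_k\le d_*$. Only blocks with $d\ge d_*/2$ occur before time $\nu$. W.o.p., $\nu\le8n$ and $\delta_\nu\ge d_*/2$.

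Put $M_k=\mu_k+k$. Apply part (a) to $K_k$, conditionally on $\mathcal F_k$. Since $\chi_k\prec\sqrt{\delta_k}$ by Lemma 5, we get
$$T-M_k\prec\sqrt{\delta_k}\qquad\text{simultaneously for all }k\le\nu. \tag{27}$$
By (20) and (26), w.o.p. for all $k\le\nu$,
$$v_k/\delta_k\ge r-L^CN/\sqrt{d_*}\ge r/2. \tag{28}$$
We always have $v_k\le L^C\delta_k$.

Let $\eta$ be the supremum in (b). For every $x$ and every $z>0$,
$$\mathbb P(|T-x|\le z)\le z/\sqrt v+2\eta. \tag{29}$$

Fix $x$ and put $F_x(M,y)=\Phi((x-M)/\sqrt y)$, with $F_x(M,0)=1_{\{M\le x\}}$. For $y>0$,
$$\partial_yF_x=\tfrac12\partial_M^2F_x,\qquad|\partial_M^i\partial_y^jF_x|\le C_{i,j}\,y^{-i/2-j}.$$
Consider the $\mathcal F_k$-measurable event $\{k<\nu,\ v_k\ge r\delta_k/2\}$. On this event $v_k\ge L^{2A}/2$, while $\Delta M_k\prec1$ and $\Delta v_k\prec1$. Taylor's formula at $(M_k,v_k)$ gives
$$\Delta F_x(M_k,v_k)=\partial_MF_x\cdot\Delta M_k+\partial_yF_x\cdot\big(\Delta v_k+(\Delta M_k)^2\big)+O_\prec(v_k^{-3/2}).$$
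If $|x-M_k|>L^C\sqrt{\delta_k}$, the left side is negligible w.o.p., by the Gaussian tail bound. So by (18) and (19), up to a negligible term,
$$\big|\mathbb E[\Delta F_x(M_k,v_k)\mid\mathcal F_k]\big|\le L^Cr^{-3/2}N\,\delta_k^{-3/2}\;1_{\{|x-M_k|\le L^C\sqrt{\delta_k}\}} .$$

Sum over $k<\min(\nu,8n)$, take expectations, and use (28). W.o.p. the block $J_d$ has at most $4d$ terms. By (27), w.o.p. the indicator vanishes throughout $J_d$ unless $|T-x|\le L^C\sqrt d$. Up to negligible terms, (29) therefore gives
$$\begin{aligned}\Big|\mathbb EF_x(M_\nu,v_\nu)-\Phi\Big(\frac{x-\mu}{\sqrt v}\Big)\Big|&\le L^Cr^{-3/2}N\sum_{d\ge d_*/2}d^{-1/2}\Big(\frac{\sqrt d}{\sqrt v}+\eta\Big)\\&\le\frac{L^Cr^{-3/2}N}{\sqrt v}+L^{C-A}\,\eta .\end{aligned} \tag{30}$$
Here the sum runs over the $O(\log n)$ blocks. Choose $A$ so that $L^{C-A}\le\frac12$.

Finally, let $z=L^C\sqrt{d_*}$ with $C$ large. By (27) and $v_\nu\le L^Cd_*$, up to negligible terms,
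$$\mathbb EF_{x-z}(M_\nu,v_\nu)\le\mathbb P(T\le x)\le\mathbb EF_{x+z}(M_\nu,v_\nu).$$
With (30) this gives $\eta\le z/\sqrt v+L^Cr^{-3/2}N/\sqrt v+\eta/2$. Since $v\ge r\delta$,
$$\eta\le L^{C}r^{-2}N/\sqrt\delta .$$
Since $r^{-1}\le L^C\delta/v$, this proves (b). ∎

## 6. Proofs of the corollaries

The inequalities of Lemma 5 hold for all cones, by the approximation in Section 2. Since $|\sigma|^2\le\delta$,
$$|\mu-\delta|\le\frac{\kappa_3^2|\beta|}{3\delta}\|\sigma\|_\infty,\qquad\frac{|\kappa_4|}{\delta}\|\sigma\|_\infty^4\le|v-\tau^2|\le|\kappa_4|\,\|\sigma\|_\infty^2. \tag{31}$$
In each proof we apply Theorem 1(b) both to $\xi$ and to a Gaussian variable, for which $\mu=\delta$ and $v=\tau^2$.

**Corollary 2.** The quantities $\delta,\tau^2,v$ all have order $n$, so both normal approximations have error $o(1)$. The two transition curves therefore agree asymptotically if and only if $\mu-\delta=o(\sqrt n)$ and $v-\tau^2=o(n)$. Since $|\beta|\le\sqrt{2n\delta}=O(\delta)$, both assertions follow from (31). ∎

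**Corollary 3.** Let $K$ be the relevant descent cone and $S$ the support of $x_0$. To estimate $\delta$, $\tau$ and $|\sigma_j|$, we may assume that $x_0$ is positive on $S$.

The polar cone consists of the vectors $z$ for which there is $\lambda\ge0$ with $z_j=\lambda$ on $S$ and $|z_j|\le\lambda$ off $S$. In the nonnegative problem, the last condition is $z_j\le\lambda$ instead. Put $\hat g_j=|g_j|$ or $\hat g_j=g_j$, respectively. Then
$$|\Pi g|^2=\min_{\lambda\ge0}\Big[\sum_{j\in S}(g_j-\lambda)^2+\sum_{j\notin S}(\hat g_j-\lambda)_+^2\Big].$$
The minimizer $\lambda_*$ is at most $\|g\|_\infty$. We have $(\Pi g)_j=g_j-\lambda_*$ on $S$, and $|(\Pi g)_j|\le|g_j|$ off $S$. Thus $\|\sigma\|_\infty\le C\sqrt{\log n}$. Trying $\lambda=\|g\|_\infty$ gives $\delta\le Ck\log n$.

By differentiating in $\lambda$, we see that $\lambda_*\ge c/10$ whenever
$$\sum_{j\in S}g_j\ge0\qquad\text{and}\qquad\sum_{j\notin S}(\hat g_j-\tfrac1{10})_+\ge\frac{n-k}{10}.$$
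Here $c$ is the constant in the statement. These two events are independent. Their probabilities are bounded below, by symmetry and by the Paley–Zygmund inequality. Hence $|\sigma_j|=\mathbb E\lambda_*\ge c'$ on $S$, where $c'>0$ depends only on $c$.

Lemma 5 now gives $\min(\tau^2,\delta)\ge|\sigma|^2\ge c'^2k$. By Lemma 5 and (31), $|\mu-\delta|+|v-\tau^2|\le L^C$. The claim is trivial unless $k$ is large enough that $v\ge\tau^2/2$. In that case Theorem 1(b) gives the result. ∎

**Corollary 4.** For $K=\mathbb R^n_+$ we have $\delta=n/2$, $\tau^2=n/4$ and $\sigma_j=(2\pi)^{-1/2}$. By Lemma 5 and (31), $|\mu-\delta|+|v-\tau^2|\le L^C$. Hence
$$|\mathbb P(T>d)-\mathbb P(T^G>d)|\le L^Cn^{-1/6}.$$
The first probability is the one in the statement. The second equals $p_{n,d}$ by Wendel's theorem.

Suppose now that only $\mathbb E|\xi|^p<\infty$. Use the truncation of Section 2 at level $n^{3/p}$, with an auxiliary event of probability $n^{-3}$. The new variable has mean $0$ and variance $1$, and is $O(n^{3/p})$. The first $d$ rows are unchanged with probability $1-O(1/n)$. The bound just proved, with $B_0=O(n^{3/p})$, tends to zero when $p>18C$. ∎

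## References

[ALMT] D. Amelunxen, M. Lotz, M. B. McCoy, J. A. Tropp, Living on the edge: phase transitions in convex programs with random data, *Inf. Inference* 3 (2014).

[ASH] E. Abbasi, F. Salehi, B. Hassibi, Universality in learning from linear measurements, *NeurIPS* (2019).

[BLM] M. Bayati, M. Lelarge, A. Montanari, Universality in polytope phase transitions and message passing algorithms, *Ann. Appl. Probab.* 25 (2015).

[Bo] E. Bolthausen, Exact convergence rates in some martingale central limit theorems, *Ann. Probab.* 10 (1982).

[DT] D. L. Donoho, J. Tanner, Observed universality of phase transitions in high-dimensional geometry, with implications for modern data analysis and signal processing, *Phil. Trans. R. Soc. A* 367 (2009).

[GNP] L. Goldstein, I. Nourdin, G. Peccati, Gaussian phase transitions and conic intrinsic volumes: Steining the Steiner formula, *Ann. Appl. Probab.* 27 (2017).

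[Go] Y. Gordon, On Milman's inequality and random subspaces which escape through a mesh in $\mathbb R^n$, Lecture Notes in Math. 1317 (1988).

[Ka] Z. Kabluchko, Central limit theorems for conic intrinsic volumes and Wiener chaos analysis of convex cones, arXiv:2611.39126 (2026).

[MT] M. B. McCoy, J. A. Tropp, From Steiner formulas for cones to concentration of intrinsic volumes, *Discrete Comput. Geom.* 51 (2014).

[OT] S. Oymak, J. A. Tropp, Universality laws for randomized dimension reduction, with applications, *Inf. Inference* 7 (2018).

[Ti] K. Tikhomirov, On the probability that the convex hull of random points contains the origin, arXiv preprint (2023).

[Ve] R. Vershynin, *High-Dimensional Probability*, first edition, Cambridge University Press (2018).

[We] J. G. Wendel, A problem in geometric probability, *Math. Scand.* 11 (1962).
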